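\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Eigenvalue density and gap probability at the hard edge for random matrix ensembles without unitary invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the eigenvalues of $XX^*/n$, where $X$ is a real or complex $n\times(n+\alpha)$ matrix whose independent entries are Gaussian plus a small bounded perturbation that does not depend on $n$. We expand the joint eigenvalue density to any prescribed order in $1/n$. The expansion holds pointwise and uniformly over all bounded spectra, including those in the large deviation regime of speed $n^2$, and its terms of order $n^2$ and $n$ are explicit. As an application, we determine the gap probability at the hard edge up to a factor $1+o(1)$ on every scale, from microscopic to macroscopic. In the complex case the potential may have a pole, and the constant term then contains the Painlev\'e III integral found by Dai, Xu and Zhang for invariant ensembles.
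\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Sample covariance matrices}
Let $\F=\mathbb R$ ($\beta=1$) or $\F=\mathbb C$ ($\beta=2$). Fix an integer $\alpha\ge0$ and put $m=n+\alpha$. The subject of this paper is the matrix
\[
M=\tfrac1nXX^*,\qquad X=(X_e)\in\F^{n\times m},
\]
where the entries $X_e$ are independent with a common density $p$. If $p$ is the Gaussian density $\varphi(z)\propto e^{-\beta|z|^2/2}$, the eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$ have the Laguerre density
\begin{equation}\label{eq:lag}
p_n^{\rm G}(\lambda)\propto\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i\lambda_i^{\hat\alpha}e^{-\beta n\lambda_i/2},\qquad \hat\alpha=\tfrac\beta2(\alpha+1)-1 .
\end{equation}
For general $p$, the singular value decomposition gives the density $p_n^{\rm G}\mathcal R_n$, where
\begin{equation}\label{eq:R}
\mathcal R_n(\lambda)=\mathbf E_\lambda\prod_e\frac{p(X_e)}{\varphi(X_e)} .
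\end{equation}
Here $\mathbf E_\lambda$ is the average over $X=U\Sigma V^*$, with $U,V$ Haar distributed and $\Sigma$ the $n\times m$ diagonal matrix with entries $\sqrt{n\lambda_i}$. The product in \eqref{eq:R} has $nm$ factors, and no closed form for its average is available.

\subsection{Gap probability for invariant ensembles}
Exact formulas such as \eqref{eq:lag} underlie the known sharp results on large gaps. Let $\beta=2$, and multiply \eqref{eq:lag} by $\exp(-n\Tr(t/M)^\nu)$, which puts a pole of order $\nu\in\mathbb N$ in the potential. Suppose that
\begin{equation}\label{eq:scaling}
4\cdot2^{-1/\nu}n^{2+1/\nu}t\to\Lambda>0 .
\end{equation}
The hard edge is then described by a kernel built from a Painlev\'e III hierarchy \cite{ACM,XDZ}, and the probability that $\lambda_{\min}>s/(4n^2)$ tends to a Fredholm determinant $\mathcal D(s;\Lambda)$. Dai, Xu and Zhang \cite[Theorem 2.1]{DXZ} proved that, as $s\to\infty$,
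\begin{equation}\label{eq:DXZ}
\log\mathcal D(s;\Lambda)=-\frac s4+\alpha\sqrt s-\frac{\alpha^2}4\log s+\int_0^\Lambda\Big(\mathsf r(y)+\frac{\alpha^2}2-\frac18\Big)\frac{dy}{2y}+\tau_\alpha+O(s^{-1/2}).
\end{equation}
The function $\mathsf r$ is the Painlev\'e transcendent called $r$ in \cite{DXZ}, and $\tau_\alpha$ is an explicit constant with $\tau_0=0$. Without the pole, \eqref{eq:DXZ} is the expansion of the Bessel determinant conjectured in \cite{TW} and proved in \cite{DKV}.

\subsection{Beyond invariant ensembles}
The hard edge limit is universal \cite{BP,TV}. Its first correction, which depends on the fourth cumulant of the entries, was found for Gaussian divisible matrices by Edelman, Guionnet and P\'ech\'e \cite{EGP}. These results control absolute errors at fixed $s$, so they do not determine the probability of a gap with $s$ growing quickly in $n$. In that regime, bounds of the form $2e^{-cs}$ are known for square matrices with sub-Gaussian entries \cite{LTT}.

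A macroscopic gap is a large deviation of the whole spectrum, at speed $n^2$. Such deviations are understood for Gaussian entries \cite{BG,HP}. For sub-Gaussian entries, the results of \cite{GH,CDG} concern an outlying eigenvalue, at speed $n$. The work closest to ours is that of Buc-d'Alch\'e and Hiesmayr \cite{BH}. They consider a GUE matrix plus a small multiple of a Wigner matrix, and compute the term of order $n^2$ in the analogue of $\log\mathcal R_n$ as a formal power series in the perturbation. They conjecture that this series converges and gives the rate function.

We treat the corresponding sample covariance model. We evaluate \eqref{eq:R} with a small relative error, and deduce formulas of the precision of \eqref{eq:DXZ} for gaps of all sizes.

\section{Statement of results}

\subsection{The joint eigenvalue density}
From now on, the entries of $X$ are independent copies of
\begin{equation}\label{eq:entry}
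z=\sigma g+\zeta,\qquad |\zeta|\le\varepsilon,\qquad \sigma^2=1-\E|\zeta|^2 .
\end{equation}
Here $g$ has density $\varphi$, and $\zeta$ is independent of $g$. The law of $\zeta$ is invariant under multiplication by the numbers of modulus one in $\F$, and does not depend on $n$. Up to normalization, this covers every bounded law with that symmetry, such as a random sign, after a large enough Gaussian has been added.

For $\mu>0$, let $\pi_\mu$ be the law of $z$ reweighted by $e^{c|z|^2}$, with $c$ chosen so that its second moment is $\mu$. Define
\[
I(\mu)=\sup_c\big\{c\mu-\log\E e^{c|z|^2}\big\},\qquad
\kappa(\mu)=\frac{\beta}{2\mu^2}\Var_{\pi_\mu}|z|^2-1,\qquad \kappa=\kappa(1),
\]
\begin{equation}\label{eq:FG}
F(\mu)=\frac\beta2(\mu-1-\log\mu)-I(\mu),\qquad G(u)=-\log(1-u)-\frac u2 .
\end{equation}
Thus $I$ is the Cram\'er function of $|z|^2$, and $\kappa$ is a multiple of the fourth cumulant. For instance, $\kappa=-\varepsilon^4$ if $|\zeta|=\varepsilon$. For a spectrum $\lambda$ we put
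\[
\mu_k=\frac1m\sum_i\lambda_i^k,\qquad \omega=\frac{\mu_2}{\mu_1^2}-2,\qquad u=\kappa(\mu_1)\,\omega .
\]

\begin{thm}\label{thm:density}
Fix $\alpha$, $R>4$ and $D\in\mathbb N$. There is $\varepsilon_0>0$ such that the following holds for every law \eqref{eq:entry} with $\varepsilon\le\varepsilon_0$. There are smooth functions $H_r=H_r(\mu_1,\dots,\mu_{2r+5})$ such that, uniformly for $\lambda\in(0,R]^n$,
\begin{equation}\label{eq:main}
\log\mathcal R_n(\lambda)=nmF(\mu_1)+nG(u)+\sum_{r=0}^{D-1}\frac{H_r}{n^r}+O(n^{-D}).
\end{equation}
At the moments of the Marchenko--Pastur law,
\begin{equation}\label{eq:H0}
H_0=-\frac12\log(1+\kappa)-\frac{\kappa^2}{2\beta}-\frac\kappa2\Big(\alpha+\frac2\beta-1\Big).
\end{equation}
\end{thm}

No regularity of $\lambda$ is assumed: the spectrum may have gaps, clusters or critical points. Since the error in \eqref{eq:main} is pointwise, the formula can be integrated against any nonnegative function on $(0,R]^n$. Hence, after reweighting by an arbitrary potential that confines the spectrum to $(0,R]$, the eigenvalue law is within $O(n^{-D})$ in total variation of that of an invariant ensemble with an extra interaction through finitely many traces.

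\begin{remark}
The theorem is perturbative, in that $\varepsilon$ is fixed but must be small in terms of $R$ and $D$. We make no claim for entries without a Gaussian part. The functions $H_r$ are determined by a finite algebraic recursion, but we give a closed form only in \eqref{eq:H0}.
\end{remark}

\subsection{Large gap asymptotics}
Put
\[
\mathcal E_n(x,t)=\E\Big[e^{-n\Tr(t/M)^\nu}\,\mathbf 1\{\lambda_{\min}>x\}\Big],
\]
and let $\mathcal E_n^{\rm G}$ be the same quantity for Gaussian entries. For $t=0$ this is the gap probability. Let $\bar\mu=\bar\mu(x)\in[x+\frac12,x+2]$ solve
\begin{equation}\label{eq:saddle}
\frac1{\bar\mu}+\frac2\beta I'(\bar\mu)=\frac1{\bar\mu-x},
\end{equation}
and define
\[
\gamma_x=\frac1{\bar\mu-x},\qquad
\mathcal I(x)=I(\bar\mu)-\frac\beta2\log\Big(1-\frac x{\bar\mu}\Big),\qquad
u_x=\kappa(\bar\mu)\Big[\Big(1-\frac x{\bar\mu}\Big)^2-1\Big].
\]

\begin{thm}\label{thm:gap}
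Fix $\alpha$, $\nu$ and $x_0,t_0>0$, and let $\varepsilon$ be small enough. Then \eqref{eq:saddle} has a unique solution for $x\in[0,x_0]$, and there is a continuous function $\mathcal C$ with $\mathcal C(0)=0$ such that
\begin{equation}\label{eq:gap}
\mathcal E_n(x,t)=\mathcal E_n^{\rm G}(\gamma_xx,\gamma_xt)\exp\Big(nm\big[\tfrac\beta2\gamma_xx-\mathcal I(x)\big]+nG(u_x)+\mathcal C(x)+o(1)\Big).
\end{equation}
This holds uniformly for $0\le x\le x_0$, with $t=0$ if $\beta=1$ and $0\le t\le t_0n^{-2-1/\nu}$ if $\beta=2$. In particular, $\mathcal E_n(x,t)/\mathcal E_n^{\rm G}(x,t)\to1$ whenever $nx\to0$.
\end{thm}

For square complex matrices, $\mathcal E_n^{\rm G}(x,0)=e^{-n^2x}$ by \eqref{eq:lag}, as observed by Edelman \cite{E}. In that case \eqref{eq:gap} reads
\[
\mathbb P(\lambda_{\min}>x)=\exp\big(-n^2\mathcal I(x)+nG(u_x)+\mathcal C(x)+o(1)\big),\qquad 0\le x\le x_0 .
\]

\subsection{Ensembles with a pole in the potential}
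Let $\beta=2$, and let $\mathbb P_{n,t}$ be the probability measure proportional to $e^{-n\Tr(t/M)^\nu}\prod_ep(X_e)\,dX$. Its entries are not independent, and it is not unitarily invariant unless $p$ is Gaussian.

\begin{thm}\label{thm:pole}
Assume \eqref{eq:scaling}, let $\varepsilon$ be as in Theorem \ref{thm:gap}, and put $x=s/(4n^2)$.
\begin{enumerate}
\item[\rm(a)] If $s=o(n)$, the ratio of $\mathbb P_{n,t}(\lambda_{\min}>x)$ to the same probability for Gaussian entries tends to $1$. For fixed $s$, both tend to $\mathcal D(s;\Lambda)$.
\item[\rm(b)] If $\alpha=0$, $s\to\infty$ and $x\le x_0$, then
\begin{equation}\label{eq:pole}
\log\mathbb P_{n,t}(\lambda_{\min}>x)=-n^2\mathcal I(x)+nG(u_x)+\mathcal C(x)+\int_0^\Lambda\Big(\mathsf r(y)-\frac18\Big)\frac{dy}{2y}+o(1).
\end{equation}
\end{enumerate}
\end{thm}

\begin{remark}
As $x\to0$, we have $\mathcal I(x)=\frac\beta2x-\frac\beta4\kappa x^2+O(x^3)$ and $G(u_x)=-\kappa x+O(x^2)$. For $s=o(n^{4/3})$, the first three terms in \eqref{eq:pole} therefore add up to
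\[
-\frac s4-\frac{\kappa s}{4n}+\frac{\kappa s^2}{32n^2}+o(1).
\]
So the range $s=o(n)$ in (a) cannot be enlarged when $\kappa\ne0$. The term $-\kappa s/(4n)$ has the same form as the correction found in \cite{EGP} for fixed $s$.
\end{remark}

\subsection{Organization of the rest of the paper}
In Section \ref{sec:gen} we write $\mathcal R_n$ as an average of spherical integrals, following the idea of \cite{J01,BP,BH}, and introduce the cumulant generating function of a fixed block of entries. In Section \ref{sec:est} we bound its derivatives. The Gaussian part of the entries smooths out the constraint on the spectrum, which reduces the problem to a uniformly log-concave measure. In Section \ref{sec:eq} we show that the block cumulants are determined, order by order, by Ward identities and by the values of the traces. Expanding group integrals through such identities is the method of \cite{GN,FG} for potentials given by traces; here the potential acts on individual entries. Theorem \ref{thm:density} is proved in Section \ref{sec:proof1}, except for \eqref{eq:H0}. That formula and Theorems \ref{thm:gap} and \ref{thm:pole} are proved in Section \ref{sec:proof2}.

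\section{Reduction to a generating function}\label{sec:gen}

We write $\langle A,B\rangle=\operatorname{Re}\Tr A^*B$. The Frobenius, operator and trace norms of a matrix are $|A|$, $\|A\|$ and $\|A\|_1$. For $k\ge2$, $\|\nabla^kf\|$ is the norm of $\nabla^kf$ as a multilinear form with respect to $|\cdot|$. In $\mathbf E_\lambda$ we take $(U,V)$ in $\mathbb G=SO(n)\times SO(m)$ or $SU(n)\times SU(m)$. This does not change the average of a function that is invariant under multiplying the last row or column by a number of modulus one.

Put $\theta=\sqrt{2\varepsilon}$. Let $\zeta'$ be $\zeta/\sigma^2$ with its law reweighted by $e^{-\beta|\zeta|^2/2\sigma^2}$, so that $|\zeta'|\le\theta^2$. For $\tau\in[0,1]$, let $\rho=\rho_\tau$ be the law of $\theta g+\tau\zeta'$, and set
\[
\ell_\tau(z)=\int e^{\beta\langle\xi,z\rangle}\rho_\tau(d\xi)=e^{\beta\theta^2|z|^2/2}\,\E e^{\beta\tau\langle\zeta',z\rangle}.
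\]
Then $p(z)/\varphi(z)=c_0e^{c_1|z|^2}\ell_1(z)$ with $c_1=O(\theta^2)$. Since $|X|^2=nm\mu_1$,
\begin{equation}\label{eq:RZ}
\mathcal R_n=(c_0e^{c_1\mu_1})^{nm}\mathcal Z_1,\qquad
\mathcal Z_\tau:=\mathbf E_\lambda\prod_e\ell_\tau(X_e)=\int e^{\Phi(\xi)}\prod_e\rho_\tau(d\xi_e),
\end{equation}
where $\Phi(\xi)=\log\mathbf E_\lambda e^{\beta\langle\xi,X\rangle}$. The density of $\rho$ is proportional to
\[
\exp\big(-\tfrac\Theta2|\xi|^2+w(\xi)\big),\qquad\Theta=\beta/\theta^2 .
\]
The function $w$ is radial, and its derivatives are cumulants of the bounded variable $\beta\tau\zeta'/\theta^2$. They are therefore bounded uniformly in $\theta$ and $\tau$.

Fix $L$ and let $B=\{1,\dots,L\}^2$. For $J\in\F^B$, define
\[
Z(J)=\mathbf E_\lambda\Big[e^{\beta\langle J,X_B\rangle}\prod_{e\notin B}\ell_\tau(X_e)\Big]=\int e^{\Phi(J\oplus\xi)}\prod_{e\notin B}\rho(d\xi_e),\qquad K(J)=\log\frac{Z(J)}{Z(0)} .
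\]
Below, the constants $C,c$ may depend on the fixed parameters. They do not depend on $n$, $\lambda$ or $\tau$, nor on $\theta$ once $\theta$ is small.

\begin{prop}\label{prop:K}
Fix $R>4$, $L,N\in\mathbb N$ and $\eta,c_*>0$. For small $\theta$ and large $n$, the following hold.
\begin{enumerate}
\item[\rm(a)] If $\lambda\in(0,R]^n$, then $K(J)\le C(1+|J|^2)$ for all $J$, $\|\nabla^2K(0)\|\le C$, and
\[
\|\nabla^kK(J)\|\le Cn^{1-k/2+\eta},\qquad 2\le k\le2N+2,\quad|J|\le n^{1/4}.
\]
\item[\rm(b)] For every $\lambda\in(0,\infty)^n$, with $\lambda\wedge R=(\min(\lambda_i,R))_i$,
\[
\log\mathcal R_n(\lambda)\le\log\mathcal R_n(\lambda\wedge R)+c_*n\sum_{\lambda_i>R}\lambda_i+C .
\]
\end{enumerate}
\end{prop}

\section{Estimates of the generating function}\label{sec:est}

This section proves Proposition \ref{prop:K}. Put $k_0=2N+4$. We assume $\lambda\in(0,R]^n$, so that $\|X\|\le\sqrt{Rn}$.

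\subsection{The spherical integral}

\begin{lem}\label{lem:sph}
If $\delta>0$ is small enough and $\|\xi\|\le\delta\sqrt n$, then $\|\nabla^k\Phi(\xi)\|\le Cn^{1-k/2}$ for $2\le k\le k_0$.
\end{lem}

\begin{proof}
Give $\mathbb G$ the Frobenius metric, for which $\mathrm{Ric}\ge cn$. For $A$ in the Lie algebra, let $\partial_A$ be the corresponding right-invariant vector field. Put
\[
[h]_j=\max_{1\le i\le j}\ \sup_{|A_1|,\dots,|A_i|\le1}\ \sup_{\mathbb G}|\partial_{A_1}\cdots\partial_{A_i}h|,\qquad f_Y=\beta\langle Y,U\Sigma V^*\rangle .
\]
Then $[f_Y]_j\le C\sqrt n\,|Y|$. A product of $X$ and at least two of the $A_i$ has trace norm at most $\|X\|$. Hence the derivatives of $f_\xi$ of orders $2,\dots,k_0+2$ are at most $C\delta n$.

Let $\Gamma(f,h)=\nabla f\cdot\nabla h$ and $\mathcal L=\Delta+\Gamma(f_\xi,\cdot)$, and let $E$ be expectation under the probability measure proportional to $e^{f_\xi}\,d\mathrm{Haar}$. For small $\delta$ we have $\mathrm{Ric}-\mathrm{Hess}f_\xi\ge cn/2$. The Bakry--\'Emery gradient bound \cite{BGL} gives $[e^{s\mathcal L}h]_1\le e^{-cns/2}[h]_1$. So the solution of $-\mathcal L\phi=h-Eh$ satisfies $[\phi]_1\le Cn^{-1}[h]_1$.

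The fields $\partial_A$ are Killing fields, so they commute with $\Delta$ and act as derivations on $\Gamma$. For a nonempty list $S$ of such fields,
\[
-\mathcal L\,\partial_S\phi=\partial_Sh+\sum_{\emptyset\ne T\subset S}\Gamma(\partial_Tf_\xi,\partial_{S\setminus T}\phi).
\]
Applying the gradient bound to $\partial_S\phi$ gives $[\phi]_j\le Cn^{-1}([h]_j+\delta n[\phi]_j)$. Therefore, for small $\delta$,
\begin{equation}\label{eq:poisson}
[\phi]_j\le Cn^{-1}[h]_j,\qquad j\le k_0 .
\end{equation}

We now use the cumulant recursion of Nourdin and Peccati \cite{NP}. For $|Y|=1$, put $h_0=f_Y$ and $h_{i+1}=\Gamma(f_Y,\phi_i)$, where $-\mathcal L\phi_i=h_i-Eh_i$. Integration by parts gives
\[
E[h_ie^{tf_Y}]=Eh_i\,Ee^{tf_Y}+tE[h_{i+1}e^{tf_Y}].
\]
Iterating shows that $\nabla^k\Phi(\xi)[Y,\dots,Y]$, the $k$th cumulant of $f_Y$, equals $(k-1)!\,Eh_{k-1}$. By \eqref{eq:poisson}, each step of the recursion uses one derivative and gains a factor $Cn^{-1/2}$. Thus $\sup|h_i|\le Cn^{(1-i)/2}$ for $1\le i<k_0$, and polarization finishes the proof.
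\end{proof}

\subsection{A truncated model}
Let $\psi$ be smooth, odd and compactly supported, with $\psi(s)=s$ on $[0,\delta/2]$ and $0\le\psi(s)\le\min(s,\delta)$ for $s\ge0$. Let $\psi_n(\xi)$ be the matrix obtained by applying $\sqrt n\,\psi(\cdot/\sqrt n)$ to the singular values of $\xi$, and put $\widetilde\Phi=\Phi\circ\psi_n$. This function is $\mathbb G$-invariant.

Apply Fourier inversion and Duhamel's formula to the Hermitian dilation of $\xi$. They express the $k$th derivative of $\psi_n$ in a unit direction $Y$ as an integral of products of unitary matrices and $k$ copies of the dilation of $Y$. This derivative is thus $O(n^{(1-k)/2})$ in Frobenius norm, and also in trace norm if $k\ge2$. The matrix $\nabla\Phi$ is an average of $\beta X$, so its operator norm is at most $\beta\sqrt{Rn}$. The chain rule and Lemma \ref{lem:sph} now give
\begin{equation}\label{eq:global}
\|\nabla^k\widetilde\Phi(\xi)\|\le Cn^{1-k/2},\qquad2\le k\le k_0,\quad\text{for all }\xi .
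\end{equation}

Define $\widetilde Z$ and $\widetilde K$ like $Z$ and $K$, with $\widetilde\Phi$ in place of $\Phi$. Let $\widetilde P_J$ be the probability measure on $\F^{B^c}$ proportional to the integrand of $\widetilde Z(J)$. For small $\theta$, the Hessian $\mathcal A$ of its potential is at least $\Theta/2$.

\begin{lem}\label{lem:flat}
For small $\theta$ and all $J$, we have $\|\nabla^2\widetilde K(J)\|\le C$, and $\|\nabla^k\widetilde K(J)\|\le Cn^{1-k/2+\eta}$ for $3\le k\le2N+3$.
\end{lem}

\begin{proof}
Fix a unit vector $Y\in\F^B$. Let $\xi=\xi(s,t)$ solve the Langevin equation
\[
d\xi=\big(-\Theta\xi+\nabla w(\xi)+\nabla_\xi\widetilde\Phi(\mathsf z)\big)\,ds+\sqrt2\,dW_s,\qquad\xi(0,t)=0,\qquad\mathsf z=(J+tY)\oplus\xi .
\]
Here $\nabla w$ acts entrywise, and the same Brownian motion is used for all $t$. A superscript $(j)$ denotes $\partial_t^j$. Let $\mathsf D$ be the Malliavin derivative, regarded as an operator from Cameron--Martin space to $\F^{B^c}$.

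Since $\mathcal A\ge\Theta/2$, we have $\|\mathsf D\xi\|\le1$ and $|\xi^{(1)}|\le1$ for small $\theta$. For $j\ge1$,
\begin{align}
\partial_s\xi^{(j)}&=-\mathcal A\xi^{(j)}+S_j,\label{eq:xi}\\
\partial_s\mathsf D\xi^{(j)}&=-\mathcal A\,\mathsf D\xi^{(j)}+\nabla^3w[\xi^{(j)},\mathsf D\xi]+\nabla^3\widetilde\Phi[\xi^{(j)},\mathsf D\xi,\cdot]+\mathsf DS_j .\label{eq:Dxi}
\end{align}
The source $S_1$ is $\nabla^2\widetilde\Phi[Y,\cdot]$. For $j\ge2$, $S_j$ is a finite sum of terms
\[
\nabla^{q+1}w[\xi^{(j_1)},\dots,\xi^{(j_q)}],\qquad\nabla^{q+1}\widetilde\Phi[\mathsf z^{(j_1)},\dots,\mathsf z^{(j_q)},\cdot],
\]
with $q\ge2$, $j_i\ge1$ and $\sum j_i=j$. For fixed $n$, all these derivatives are bounded uniformly in $s$.

Write $|\cdot|_p$ for the $\ell^p$ norm of the entries. We claim that for $1\le j\le2N+2$ there is $c_j$ with the following property. For every $p\ge2$, if $\theta$ is small enough in terms of $p$, then uniformly in $s$ and $t$,
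\begin{equation}\label{eq:claim}
\Big\|\,n^{-1/2}|\xi^{(j)}|+|\xi^{(j)}|_\infty+\|\mathsf D\xi^{(j)}\|\,\Big\|_{L^p}\le Cn^{-j/2+c_j/p}.
\end{equation}
We use induction on $j$, applying the lower order bounds with exponent $(j+1)p$ together with H\"older's inequality.

In a $w$-term of $S_j$, bound one factor in $\ell^2$ and the others in $\ell^\infty$. In a $\widetilde\Phi$-term, use \eqref{eq:global}. This gives $|S_j|=O(n^{(1-j)/2+c/p})$ in $L^p$, and by \eqref{eq:xi} the same bound holds for $|\xi^{(j)}|$.

In the same way, the last two terms of \eqref{eq:Dxi} have operator norm $O(n^{-j/2+c/p})$ in $L^p$. Their Schatten $p$-norm $\|\cdot\|_{S^p}$ is larger by a factor of at most $(\beta nm)^{1/p}$. The operator $\nabla^3w[\xi^{(j)},\cdot]$ acts entrywise, so its Schatten $p$-norm is at most $C|\xi^{(j)}|_p$. Put
\[
\mathsf N=\sup_s\big\||\xi^{(j)}|_p\big\|_{L^p},\qquad\mathsf M=\sup_s\big\|\,\|\mathsf D\xi^{(j)}\|_{S^p}\big\|_{L^p}.
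\]
Then \eqref{eq:Dxi} gives $\mathsf M\le C\Theta^{-1}(\mathsf N+n^{-j/2+c'/p})$.

Every $e\notin B$ lies in a row or a column that does not meet $B$. Changing the signs of that line and of a second, parallel such line is a symmetry of the equation, so $\E\xi_e^{(j)}=0$. The Gaussian Poincar\'e inequality $\|f-\E f\|_{L^p}\le C_p\||\mathsf Df|\|_{L^p}$ \cite{Pi} then gives
\[
\mathsf N^p\le C_p^p\,\E\sum_e|\mathsf D\xi_e^{(j)}|^p\le C_p^p\,\mathsf M^p .
\]
The last step uses that the $\ell^p$ norm of the row lengths of an operator is at most its Schatten $p$-norm when $p\ge2$. For large $\Theta$, the two inequalities between $\mathsf M$ and $\mathsf N$ prove \eqref{eq:claim}.

Finally, $\partial_t\widetilde K(J+tY)=\lim_{s\to\infty}\E\langle\nabla\widetilde\Phi(\mathsf z),Y\rangle$. The $(k-1)$st derivative in $t$ of the expectation is a sum of terms $\E\nabla^{q+1}\widetilde\Phi[Y,\mathsf z^{(j_1)},\dots,\mathsf z^{(j_q)}]$ with $\sum j_i=k-1$. Each is $O(n^{1-k/2+c/p})$, and for $k=2$ it is $O(1)$. These bounds control finite differences in $t$, so they pass to the limit $s\to\infty$. Take $p$ large and polarize.
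\end{proof}

\subsection{Removing the truncation}
Let $|J|\le\delta\sqrt n/8$, and let $\mathsf d$ be the Frobenius distance from $J\oplus\xi$ to the ball $\{\|\cdot\|\le\delta\sqrt n/4\}$. If $s_i$ are the singular values of $J\oplus\xi$, then $\mathsf d^2=\sum(s_i-\delta\sqrt n/4)_+^2$.

Under $\widetilde P_J$, the matrix $\xi$ is centered, and $1$-Lipschitz functions of $\xi$ are sub-Gaussian with variance parameter $2/\Theta$ \cite{BGL}. A net argument shows that $\|\xi\|\le C\theta\sqrt n$ with probability at least $1/2$. For small $\theta$ the median of $\mathsf d$ is therefore zero, and
\[
\widetilde P_J(\mathsf d>y)\le2e^{-c\Theta y^2}.
\]
The functions $\Phi$ and $\widetilde\Phi$ agree unless $\mathsf d\ge\delta\sqrt n/4$, and in all cases
\[
|\Phi-\widetilde\Phi|\le\beta\sqrt{Rn}\sum_{s_i>\delta\sqrt n/2}s_i\le C\mathsf d^2 .
\]
Consequently, for large $\Theta$,
\begin{equation}\label{eq:compare}
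Z(J)=\widetilde Z(J)\big(1+O(e^{-cn})\big),\qquad
\int e^{\Phi(J\oplus\xi)+\mathsf d^2/\delta}\prod_{e\notin B}\rho(d\xi_e)\le CZ(J).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:K}]
Since $|X_e|\le\sqrt{Rn}$, each derivative of $K$ is bounded by a power of $n$. Interpolating between these bounds and \eqref{eq:compare} shows that the derivatives of $K-\widetilde K$ up to order $2N+2$ are exponentially small for $|J|\le n^{1/4}$. Lemma \ref{lem:flat} then gives the derivative bounds in (a). As $\widetilde K$ is even, it also gives $K\le C(1+|J|^2)$ for $|J|\le\delta\sqrt n/8$. For larger $J$, use $K\le C\sqrt n\,|J|$.

For (b), put $\mathsf S=\sum_{\lambda_i>R}\lambda_i$ and write $X=X^0+X^1$, where $X^0$ corresponds to $\lambda\wedge R$. Then $\|X^1\|_1\le\sqrt n\,\mathsf S$ and $|X^1|^2\le n\mathsf S$. Taking $B$ empty, we get
\[
\langle\xi,X^1\rangle\le\tfrac14\delta n\mathsf S+\mathsf d\sqrt{n\mathsf S}\le\tfrac54\delta n\mathsf S+\mathsf d^2/(4\delta).
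\]
Insert this in \eqref{eq:RZ} and apply \eqref{eq:compare} to $\lambda\wedge R$. This proves (b), provided $\delta$ and $\theta$ were chosen so that $\frac54\beta\delta+|c_1|\le c_*$.
\end{proof}

\section{Equations for the block cumulants}\label{sec:eq}

\subsection{Formal expansions}
Let $\mathcal P_k$ be the space of real homogeneous polynomials of degree $2k$ on $\F^B$ that are invariant under permutations of rows and of columns, and under multiplication of a row or column by a number of modulus one. We regard an entry as an edge joining its row to its column. Each monomial of an element of $\mathcal P_k$ is then a multigraph with even degrees. By Proposition \ref{prop:K},
\begin{equation}\label{eq:taylor}
K(J)=\sum_{k=1}^Nn^{1-k}P_k(J)+O\big(n^{-N+\eta}|J|^{2N+2}\big),\qquad|J|\le n^{1/4}.
\end{equation}
Here $P_k\in\mathcal P_k$ has coefficients $O(n^\eta)$, and $P_1=\frac\beta2v|J|^2$ with $0\le v\le C$.

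We shall integrate derivatives of $e^K$, multiplied by polynomials, with some entries of $J$ set to zero and the others distributed according to $\rho$ or $\partial_\tau\rho$. Every derivative of $Z$ is at most $n^CZ$, and $\rho$ has Gaussian tails of variance $O(\theta^2)$. By Proposition \ref{prop:K}, the region $|J|>\log n$ thus contributes less than any power of $n$. In the remaining region we insert \eqref{eq:taylor}, with the corresponding Taylor bounds for derivatives, and expand $e^{K-P_1}$ in powers of $1/n$.

The result is the \emph{formal expansion} of the integral. Its coefficients are polynomials in $P_2,P_3,\dots$ that depend smoothly on $(\tau,v)$. Stopping before the term $n^{-r}$ leaves an error $O(n^{-r+C\eta})$, which we denote by $O_*(n^{-r})$, as long as $N$ is large compared with $r$ and the order of the derivative. Identities between series in $1/n$ are meant in this sense.

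For a given $D$, only finitely many such integrals occur, multiplied by fixed powers of $n$. We choose $L$ and $N$ large enough for all of them, then $\eta$ so that $C\eta<1$, and finally $\theta$.

When an identity depends on a matrix parameter, we compare its Taylor coefficients at zero. To count powers of $n$, we write that parameter as $\sqrt n\,j$ and work with formal power series in $j$.

For a scalar $\xi$ with law proportional to $e^{\beta v|\xi|^2/2}\rho(d\xi)$, put
\[
\varsigma=\E|\xi|^2=O(\theta^2),\qquad\chi=\tfrac\beta2\Var|\xi|^2-\varsigma^2=O(\theta^4),\qquad\mathfrak m(v)=v+v^2\varsigma .
\]
Then $\mathfrak m'(v)=1+O(\theta^2)$ on bounded sets.

\subsection{Ward identities}
Let $H$ be a traceless anti-Hermitian $L\times L$ matrix over $\F$, and let $\delta_H$ denote differentiation along left multiplication by $e^{tH}$. The derivative of $e^\Phi$ along this action vanishes, and it is a sum of $m$ terms, one for each column. Integrate all entries outside $\{1,\dots,L\}\times\{1,\dots,L-1\}$ against $\rho$. The columns $L,\dots,m$ contribute equally, so
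\begin{equation}\label{eq:ward}
\int\big[\delta_H^{J}+(m-L+1)\delta_H^{\xi}\big]Z(J,\xi)\,\rho^{\otimes L}(d\xi)=0 .
\end{equation}
Here $J\in\F^{L\times(L-1)}$, and $\xi$ is the last column of the block.

Write $K(\sqrt n\,j,\xi)=\sum_{d\ge0}n^{1-d}Q_d(j,\xi)$, where $Q_d$ collects the terms of degree $2d$ in $\xi$ of all the $P_k$. In particular,
\[
Q_0=\sum_kP_k(j,0),\qquad Q_1=\tfrac\beta2\xi^*A\xi,\qquad A=vI+A_1+A_2+\cdots .
\]
The Hermitian matrix $A_i$ has degree $2i$ in $j$ and is linear in $P_{i+1}$. Let $\Omega(A)$ be the mean of $\xi\xi^*$ under the law proportional to $e^{Q_1}\rho^{\otimes L}$.

\begin{lem}\label{lem:ward}
For $2\le k<L$,
\begin{equation}\label{eq:W}
\delta_HP_k(j,0)+\mathcal W_k+\sum_{r\ge1}n^{-r}\mathcal W_{k,r}=0,
\end{equation}
where $\mathcal W_k$ is the part of degree $2k$ in $j$ of
\begin{equation}\label{eq:Wk}
\tfrac\beta2\Tr\big([A-vI,H]\,(\Omega(A)-\varsigma I)\big).
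\end{equation}
The term $\mathcal W_{k,r}$ involves only $P_{k'}$ with $k'\le k+2r$, and $\mathcal W_k$ involves only $P_{k'}$ with $k'\le k$. For $k\ge3$, $\mathcal W_k$ is affine in $P_k$, with linear part of norm $O(\theta^4|P_2|)$. The same statements hold with rows and columns exchanged.
\end{lem}

\begin{proof}
Dividing \eqref{eq:ward} by $ne^{nQ_0}$ gives
\[
\int\Big[\sum_{d\ge0}n^{-d}\delta_H^jQ_d+\frac{m-L+1}n\sum_{d\ge1}n^{1-d}\delta_H^\xi Q_d\Big]\exp\Big(\sum_{d\ge1}n^{1-d}Q_d\Big)\rho^{\otimes L}(d\xi)=0 .
\]
Divide further by $\int e^{Q_1}\rho^{\otimes L}$. We have $\delta_H^\xi Q_1=\frac\beta2\xi^*[A,H]\xi$ and $\Tr[A,H]=0$. So the term of order $n^0$ is $\delta_HQ_0$ plus \eqref{eq:Wk}. The term of order $n^{-r}$ involves $Q_d$ with $d\le r+1$, and its part of degree $2k$ involves $P_{k'}$ with $k'\le k+r+1$.

The expression \eqref{eq:Wk} is at least quadratic in $A-vI$. Its part of degree $2k$ therefore contains only $A_1,\dots,A_{k-1}$, and $A_{k-1}$ appears only in products with $A_1$. The coefficients of these products are covariances of quadratic monomials in $\xi$, which are $O(\theta^4)$.
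\end{proof}

\subsection{Trace identities}
The Ward identities do not detect the part of $P_k$ that is invariant under the orthogonal or unitary groups. That part is fixed by the spectrum.

Let $k=k_1+k_2\le L$ with $k_1\ge1$, and let $B'=\{1,\dots,k_2\}^2$. Let $\pi_0$ be a simple cycle of length $2k_1$ in $B$ that avoids the rows and columns of $B'$. For $k_1=1$, this means one edge traversed twice. For a closed walk $\pi$, let $X_\pi$ be the corresponding monomial in $\Tr(XX^*)^{k_1}$. Let $\partial_\pi$ be the constant coefficient differential operator that multiplies $e^{\beta\langle J,X\rangle}$ by $X_\pi$.

\begin{lem}\label{lem:trace}
For $k=1$, we have $\mathfrak m(v)+\sum_{r\ge1}n^{-r}\mathcal T_r=\mu_1$. For $k\ge2$ and $j\in\F^{B'}$,
\begin{equation}\label{eq:T}
\mathfrak c_{k_1}\,(\partial_{\pi_0}P_k)(j,0)+\mathcal T+\sum_{r\ge1}n^{-r}\mathcal T_r=\mu_{k_1}\mathbf 1_{k_2=0},
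\end{equation}
where $\mathfrak c_1=\mathfrak m'(v)$ and $\mathfrak c_{k_1}=(1+v\varsigma)^{2k_1}$ for $k_1\ge2$. The term $\mathcal T$ involves only $P_{k'}$ with $k'<k$. The term $\mathcal T_r$ involves only $P_{k'}$ with $k'\le k+r$.
\end{lem}

\begin{proof}
For $J\in\F^{B'}$, let $E_J$ be the average $\mathbf E_\lambda$ reweighted by $e^{\beta\langle J,X_{B'}\rangle}\prod_{e\notin B'}\ell_\tau(X_e)$. Then
\begin{equation}\label{eq:tr}
\mu_{k_1}=\frac1{mn^{k_1}}\sum_\pi E_JX_\pi,
\end{equation}
where $\pi$ runs over closed walks of length $2k_1$. Call a row or column \emph{outer} if it does not meet $B'$, and group the walks by relabelling of outer indices. A class with $V$ distinct outer indices has $n^V(1+O(1/n))$ members, and this number is a polynomial in $n$. It has a representative $\pi$ inside $B$, for which
\begin{equation}\label{eq:ratio}
E_JX_\pi=\frac{\int\partial_\pi Z(J,\xi)\,\rho^\otimes(d\xi)}{\int Z(J,\xi)\,\rho^\otimes(d\xi)},\qquad\xi\in\F^{B\setminus B'}.
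\end{equation}

We first show that no positive powers of $n$ occur in \eqref{eq:tr} when $J=\sqrt n\,j$. Identify all rows and columns of $B'$ with a single vertex $*$. A term of $K(\sqrt n\,j,\xi)$ of degree $d>0$ in $\xi$ carries the factor $n^{1-d/2}$. Its $\xi$-edges form a loopless multigraph with even degrees, so it splits into closed walks of length at least $2$.

Cancel $Z(J,0)$ in \eqref{eq:ratio}. The expansion of the denominator then starts at order $n^0$, with a nonzero constant term in $j$. Let $l$ be the number of steps of $\pi$ outside $B'$. Each of the other steps is a derivative in $J$, and contributes at most a factor $n^{1/2}$. A term of the numerator that uses monomials of $K-P_1$ of degrees $d_1,d_2,\dots$ in $\xi$ thus carries a power of $n$ that is at most
\[
k_1-\frac l2-\sum_i\Big(\frac{d_i}2-1\Big).
\]
This term vanishes unless every entry of $\xi$ occurs an even number of times in $\pi$ and these monomials together.

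Suppose $l>0$. Attach a polygon to the contracted walk $\pi$ and to each closed walk in the monomials. Glue in pairs the sides that carry the same entry, matching their endpoints. The component containing $\pi$ is a closed surface. By Euler's formula, its number of vertices is at most
\[
2+\sum_{\rm faces}\Big(\frac{\rm length}2-1\Big)\le1+\frac l2+\sum_i\Big(\frac{d_i}2-1\Big).
\]
This number is at least $V$, and at least $V+1$ if $\pi$ visits $*$. So a class contributes to the sum in \eqref{eq:tr} with power at most $k_1+1$, and at most $k_1$ if it visits $*$. The latter bound also holds for $l=0$. Hence \eqref{eq:tr} is a series in nonnegative powers of $1/n$.

Now take the part of degree $2k_2$ in $j$. In terms of the unscaled variable $J$, we are multiplying a Taylor coefficient of \eqref{eq:ratio} by a factor of order $n^{k_2+V-k_1-1}\le n^{k-1}$. Each occurrence of $P_{k'}$ carries a factor $n^{1-k'}$. So only $k'\le k+r$ can occur at order $n^{-r}$. At order $n^0$, the polynomial $P_k$ with $k\ge2$ occurs only if $V=2k_1$, that is, if $\pi=\pi_0$. It then occurs linearly, and with no other $P_{k'}$, $k'\ge2$.

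If $k_1\ge2$, the only monomial in $\xi$ that survives integration is the one matching $\pi_0$. Each of its edges contributes a factor $1+v\varsigma$. If $k_1=1$, the Gaussian term $P_1$ alone gives $E_J|X_e|^2=\mathfrak m(v)$. To first order, $P_k$ shifts $v$ at the edge $e$ of $\pi_0$ by $\partial_{\pi_0}P_k$, and the shifts at the other edges cancel in the ratio. This gives the stated coefficients and the equation for $k=1$.
\end{proof}

\subsection{Solution of the equations}
We begin with $k=2$. There are five multigraphs with four edges and even degrees, so we may write
\[
P_2=\frac\beta4\Big[a\Tr(JJ^*)^2+b\sum_i(JJ^*)_{ii}^2+b'\sum_i(J^*J)_{ii}^2+c\sum_e|J_e|^4+c'|J|^4\Big].
\]
All equalities in the rest of this computation hold up to $O_*(1/n)$.

Lemma \ref{lem:trace} with $(k_1,k_2)=(1,1)$ gives $c'=0$. For $(k_1,k_2)=(2,0)$, the cycle contributes $(1+v\varsigma)^4a$, and each of the two classes with three vertices contributes $\mathfrak m(v)^2=\mu_1^2$. Thus
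\begin{equation}\label{eq:a}
(1+v\varsigma)^4a=\mu_2-2\mu_1^2 .
\end{equation}
Put $S=jj^*$. Then $A_1=aS+b\diag S+c'|j|^2I$, and
\[
\Omega(A)=\varsigma I+\varsigma^2A_1+\chi\diag A_1+\cdots .
\]
The Ward identity \eqref{eq:W} becomes
\[
\big(b-\chi a(a+b)\big)\Tr\big([H,S]\diag S\big)+\frac c2\,\delta_H\sum_e|j_e|^4=0 .
\]
The first polynomial contains monomials involving two columns, and the second does not. Using the column identity as well, we obtain
\begin{equation}\label{eq:b}
c=c'=0,\qquad b=b'=\frac{\chi a^2}{1-\chi a}.
\end{equation}
Note that $|\chi a|\le1/2$ for small $\theta$, by \eqref{eq:a}.

\begin{prop}\label{prop:sol}
Fix $k_*<L$. For $k\ge1$ and $i\ge0$ with $k+2i\le k_*$,
\[
P_k=\sum_{r=0}^in^{-r}P_{k,r}(\tau,\mu_1,\dots,\mu_{k+2r})+O_*(n^{-i-1}),
\]
where the functions $P_{k,r}$ are smooth.
\end{prop}

\begin{proof}
Consider the linear map that sends $P\in\mathcal P_k$ to the collection of all $\delta_HP(j,0)$, their column analogues, and all $(\partial_{\pi_0}P)(j,0)$ with $k_1+k_2=k$. We claim that it is injective.

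A monomial of $\delta_HP$ involves at most $k<L$ columns. So $\delta_HP(j,0)=0$ implies $\delta_HP=0$, and the same holds for the column action. An element of the kernel is therefore invariant under both orthogonal or unitary groups. It is then a linear combination of the products $\prod_i\Tr(JJ^*)^{l_i}$, over partitions $(l_i)$ of $k$. The monomial formed by disjoint simple cycles of lengths $2l_i$ occurs in exactly one of these products. Its coefficient is read off from $\partial_{\pi_0}P$ with $k_1=l_1$. Hence $P=0$.

We now argue by induction on $i$, and for fixed $i$ by induction on $k$. In \eqref{eq:W} and \eqref{eq:T}, a term of order $n^{-r}$ with $1\le r\le i$ involves $P_{k'}$ with $k'\le k+2r$. These are known to relative order $n^{-(i-r)}$ by the induction hypothesis, since $k'+2(i-r)\le k_*$. The $P_{k'}$ with $k'<k$ are known to order $n^{-i}$. The terms with $r>i$ are $O_*(n^{-i-1})$ by \eqref{eq:taylor}.

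It remains to invert the leading part of the equations. For $k=1$, we invert $\mathfrak m$. For $k=2$, the system is triangular, as in \eqref{eq:a} and \eqref{eq:b}; in particular $P_2$ is bounded independently of $\theta$. For $k\ge3$, the system is linear in $P_k$, and its matrix differs by $O(\theta^2)$ from the injective map above. It therefore has a bounded left inverse that depends smoothly on the parameters. In each case, the solution has an expansion of the stated form.
\end{proof}

\section{Proof of Theorem \ref{thm:density}}\label{sec:proof1}

Let $Z_1(\xi)$ be the integral of $Z$ against $\rho$ in all entries of $B$ except $(1,1)$. By the symmetry between the entries,
\[
\partial_\tau\log\mathcal Z_\tau=nm\,\frac{\int Z_1\,\partial_\tau\rho}{\int Z_1\,\rho}.
\]
Take the formal expansion of the ratio and insert Proposition \ref{prop:sol} with $k_*=2D+5$. The coefficient $P_{k,r'}$ enters only at orders $n^{-r}$ with $r\ge k-1+r'$. Hence
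\begin{equation}\label{eq:dtau}
\partial_\tau\log\mathcal Z_\tau=nm\sum_{r=0}^{D+2}n^{-r}f_r(\tau,\mu_1,\dots,\mu_{2r+1})+O(n^{-D})
\end{equation}
with smooth $f_r$. Since $\log\mathcal Z_0=\frac\beta2\theta^2nm\mu_1$, integration in $\tau$ gives an expansion of the form \eqref{eq:main}. It remains to identify the first two terms.

From here on, $v=\mathfrak m^{-1}(\mu_1)$, and $a,b$ denote the leading values given by \eqref{eq:a} and \eqref{eq:b}. Let $\pi^\tau$ be the probability measure on $\F$ with density proportional to $\ell_\tau(z)e^{-\beta|z|^2/2v}$. It is the law of $v\xi+\sqrt v\,g$, where $\xi$ has law proportional to $e^{\beta v|\xi|^2/2}\rho_\tau$. So its second moment is $\mu_1$ for every $\tau$, and $\pi^1=\pi_{\mu_1}$.

Put $\kappa_\tau=\frac\beta2\mu_1^{-2}\Var_{\pi^\tau}|z|^2-1$. Additivity of fourth cumulants gives $\kappa_\tau\mu_1^2=v^4\chi$. Since $1+v\varsigma=\mu_1/v$, we obtain
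\begin{equation}\label{eq:u}
a=\frac{v^4\omega}{\mu_1^2},\qquad u_\tau:=\kappa_\tau\omega=\chi a,\qquad a+2b=a\,\frac{1+u_\tau}{1-u_\tau}.
\end{equation}

Up to a constant factor, the formal expansion of $Z_1$ begins with
\[
e^{\beta v|\xi|^2/2}\Big(1+\frac1n\Big[\frac\beta4(a+2b)|\xi|^4+\text{const}\cdot|\xi|^2\Big]\Big).
\]
This is the Laplace transform of a multiple of $e^{-\beta|z|^2/2v}(1+q(z)/n)\,dz$. Here $q$ is a quadratic polynomial in $|z|^2$ with leading coefficient $q_*=\frac\beta4(a+2b)v^{-4}$.

Let $h$ be either $|z|^2$ or $\partial_\tau\log\ell_\tau$. The mean of $h(X_{11})$ under $\mathbf E_\lambda$ reweighted by $\prod_e\ell_\tau(X_e)$ is then
\[
\pi^\tau(h)+\frac1n\Cov_{\pi^\tau}(h,q)+O_*(n^{-2}).
\]
For $h=|z|^2$ this mean equals $\mu_1$ exactly, so $\Cov_{\pi^\tau}(|z|^2,q)=0$. For $h=\partial_\tau\log\ell_\tau$ it equals $(nm)^{-1}\partial_\tau\log\mathcal Z_\tau$. This last $h$ differs from the logarithmic $\tau$-derivative of the density of $\pi^\tau$ by an affine function of $|z|^2$. The mass and the second moment of $\pi^\tau$ do not depend on $\tau$. Therefore, by \eqref{eq:u},
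\[
f_1=\int q\,\partial_\tau\pi^\tau=q_*\,\partial_\tau\pi^\tau(|z|^4)=\frac\omega2\,\frac{1+u_\tau}{1-u_\tau}\,\partial_\tau\kappa_\tau=\partial_\tau G(u_\tau).
\]
As $u_0=0$ and $u_1=u$, the integral of $f_1$ is $G(u)$.

By the envelope theorem, $f_0=\pi^\tau(\partial_\tau\log\ell_\tau)=\partial_\tau F_\tau(\mu_1)$, where
\[
F_\tau(\mu)=\min_c\Big\{c\mu+\log\int\ell_\tau e^{-c|z|^2}dz\Big\}-\min_c\Big\{c\mu+\log\int e^{-c|z|^2}dz\Big\}.
\]
We have $F_0(\mu)=\frac\beta2\theta^2\mu$. The function $\log c_0+c_1\mu+F_1(\mu)$ is given by the same formula with $p/\varphi$ in place of $\ell_\tau$. It is thus the Gaussian Cram\'er function minus $I$, which is $F$. In view of \eqref{eq:RZ}, this proves \eqref{eq:main}. \qed

\medskip
We record one more consequence. We have
\[
f_0=\partial_\tau\log\int e^{\beta v|\xi|^2/2}\rho_\tau(d\xi),\qquad u=\chi\,(1+v\varsigma)^{-4}(\mu_2-2\mu_1^2),
\]
where $v$ is held fixed in the first derivative. Hence $F$ and $G(u)$ are smooth functions of $(\mu_1,\mu_2)$ up to $\mu_1=0$, and on bounded sets
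\begin{equation}\label{eq:small}
|F'|+|F''|+|G(u)|+|\nabla_{(\mu_1,\mu_2)}G(u)|=O(\theta^2).
\end{equation}

\section{Proofs of Theorems \ref{thm:gap} and \ref{thm:pole}}\label{sec:proof2}

\subsection{The Gaussian ensemble conditioned on a gap}
Let $0\le x\le2x_0$ and $0\le t\le2t_0n^{-2-1/\nu}$, with $t=0$ if $\beta=1$. Let $\mathbb Q=\mathbb Q_{x,t}$ be the probability measure on $(0,\infty)^n$ with density proportional to
\[
e^{-T}\prod_{i<j}|y_i-y_j|^\beta\prod_i(x+y_i)^{\hat\alpha}e^{-\beta ny_i/2},\qquad T=n\sum_i\Big(\frac t{x+y_i}\Big)^\nu .
\]
It is the law of $y_i=\lambda_i-x$ under the measure that defines $\mathcal E_n^{\rm G}(x,t)$.

Given $R_0$, choose a smooth function $f$ with $0\le f(y)\le y^2$ that equals $y^2$ on $[0,R_0]$ and is constant near infinity. Put
\[
q_1=\sum y_i-n,\qquad q_2=\sum f(y_i)-2n,\qquad\mathsf S_0=\sum_{y_i>R_0}y_i .
\]

\begin{lem}\label{lem:Q}
For a sufficiently large constant $R_0$, the following hold for large $n$, uniformly in $x$ and $t$.
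\begin{enumerate}
\item[\rm(a)] The empirical measure of $y$ converges in probability to the Marchenko--Pastur law, and $\mathbb Q(\mathsf S_0>S)\le e^{-cnS}$ for $S\ge R_0$.
\item[\rm(b)] For $|t_1|\le n/4$, we have $|\log\E_{\mathbb Q}e^{t_1q_1}|\le C(|t_1|+t_1^2)$.
\item[\rm(c)] For $|t_1|,|t_2|\le1$,
\[
\log\E_{\mathbb Q}e^{t_1q_1+t_2q_2}=t_1e_1(x)+t_2e_2(x)+\beta^{-1}(t_1^2+8t_1t_2+18t_2^2)+o(1).
\]
The functions $e_1,e_2$ are continuous, with $e_1(0)=\alpha$ and $e_2(0)=3\alpha+2/\beta-1$.
\end{enumerate}
\end{lem}

\begin{proof}
We first control the pole, for which $\beta=2$ and $\hat\alpha\ge0$. Let $\mathbb Q'$ be $\mathbb Q_{x,0}$, possibly reweighted by one of the exponentials in (b) or (c). Translating every $y_i$ by $n^{-3/2}$ lowers its density by a factor of at most $e^{C\sqrt n}$. Hence $\mathbb Q'(y_{\min}>n^{-3/2})\ge e^{-C\sqrt n}$. On this event $T\le C\sqrt n$, so $\E_{\mathbb Q'}e^{-T}\ge e^{-C\sqrt n}$. By Jensen's inequality,
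\begin{equation}\label{eq:ET}
\E T\le C\sqrt n
\end{equation}
under $\mathbb Q$ and under all these reweightings of $\mathbb Q$.

Let $\mathbb Q^0$ be the Laguerre law \eqref{eq:lag} with exponent $\min(\hat\alpha,0)$. It is the eigenvalue law for a Gaussian matrix with $\alpha=0$ or $1$. Bounding the normalization from below by Jensen's inequality, and using the previous paragraph, we get
\[
d\mathbb Q/d\mathbb Q^0\le\exp\Big(Cn+C\sum y_i\Big).
\]
Since $\sum y_i$ has a gamma law under $\mathbb Q^0$, this density has norm at most $e^{Cn}$ in $L^2(\mathbb Q^0)$.

Under $\mathbb Q^0$, the empirical measure lies outside a given neighbourhood of the Marchenko--Pastur law with probability at most $e^{-cn^2}$ \cite{HP}. For $R_0\ge36$, the quantity $\mathsf S_0$ is at most four times the squared distance from $X/\sqrt n$ to the ball $\{\|\cdot\|\le3\}$. Gaussian concentration thus gives $\mathbb Q^0(\mathsf S_0>S)\le2e^{-cnS}$, with an absolute constant $c$. The Cauchy--Schwarz inequality proves (a) once $R_0$ is large.

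Next, $\mathbb Q(\sum f(y_i)>3n)\le e^{-c'n^2}$. So the reweightings in (c) have densities of norm at most $e^{Cn}$ in $L^2(\mathbb Q)$, with $C$ independent of $R_0$. After enlarging $R_0$, (a) holds for them as well.

We now use loop equations, as in \cite{J98}. Put $p_j=\sum y_i^j$. Under $\mathbb Q$ reweighted by $e^{t_1q_1+t_2q_2}$, integration by parts along the vector field $y^j$, $j=1,2$, gives
\begin{multline}\label{eq:loop}
\E\Big[jp_{j-1}+\beta\sum_{i<l}\frac{y_i^j-y_l^j}{y_i-y_l}+\hat\alpha\sum_i\frac{y_i^j}{x+y_i}\\
-\Big(\frac{\beta n}2-t_1\Big)p_j+t_2\sum_iy_i^jf'(y_i)\Big]=O(\sqrt n).
\end{multline}
There is no boundary term at $y=0$. The right side comes from $T$ and is bounded by \eqref{eq:ET}. For $j=1$ and $t_2=0$, we obtain $\E q_1=O(1+|t_1|)$. Integration in $t_1$ proves (b).

For (c), let $\phi_j(x)$ be the Marchenko--Pastur mean of $y^j/(x+y)$, and recall that the first three moments are $1,2,5$. By (a) and \eqref{eq:loop},
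\begin{align*}
\E q_1&=\tfrac2\beta\big(1-\tfrac\beta2+\hat\alpha\phi_1(x)+t_1+4t_2\big)+o(1),\\
\E q_2&=2\E q_1+\tfrac2\beta\big(2-\beta+\hat\alpha\phi_2(x)+2t_1+10t_2\big)+o(1).
\end{align*}
The convergence is uniform in $x$, because $y/(x+y)$ is monotone and bounded, and $y^2/(x+y)$ is $1$-Lipschitz. Integrate in $(t_1,t_2)$ and use $\phi_1(0)=\phi_2(0)=1$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:gap} and \eqref{eq:H0}}
We apply Theorem \ref{thm:density} with $D=1$ and $R=x_0+2R_0$. Equation \eqref{eq:saddle} is equivalent to
\[
\bar\mu=x+\Big(1-\frac2\beta F'(\bar\mu)\Big)^{-1}.
\]
By \eqref{eq:small}, it has a unique solution, which is smooth in $x$. Also $\gamma:=\gamma_x=1-\frac2\beta F'(\bar\mu)\in[\frac12,2]$.

Multiplying \eqref{eq:lag} by $e^{nmF'(\bar\mu)\mu_1}$ rescales the eigenvalues by $1/\gamma$ and produces the factor $\gamma^{-\beta nm/2}$. From \eqref{eq:FG} and $\gamma\bar\mu=1+\gamma x$, we get
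\[
F(\bar\mu)-\bar\mu F'(\bar\mu)-\tfrac\beta2\log\gamma=\tfrac\beta2\gamma x-\mathcal I(x).
\]
We therefore have the exact identity
\[
\mathcal E_n(x,t)=\mathcal E_n^{\rm G}(\gamma x,\gamma t)\,e^{nm[\beta\gamma x/2-\mathcal I(x)]+nG(u_x)}\;\E_{\mathbb Q}e^{\Xi},
\]
where $\mathbb Q=\mathbb Q_{\gamma x,\gamma t}$, $\lambda_i=x+y_i/\gamma$, and
\[
\Xi=\log\mathcal R_n(\lambda)-nm\big[F(\bar\mu)+F'(\bar\mu)(\mu_1-\bar\mu)\big]-nG(u_x).
\]
Under $\mathbb Q$, the first two moments of $\lambda$ converge to $\bar\mu$ and $\bar\mu_2=\bar\mu^2+\gamma^{-2}$. The value of $u$ at this point is $u_x$. Moreover, $m(\mu_1-\bar\mu)=q_1/\gamma-\alpha\bar\mu$.

We first show that $e^\Xi$ is uniformly integrable. Put $\hat q=\min(q_1^2,n|q_1|)$. By Lemma \ref{lem:Q}(b), $\E_{\mathbb Q}e^{c\hat q}\le C$ for some $c>0$.

If $\mathsf S_0=0$, then $\lambda_{\max}\le R$, and \eqref{eq:main} and \eqref{eq:small} give
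\[
\Xi\le C\theta^2(\hat q+|q_2|)+C.
\]
If $\mathsf S_0>0$, then $\mathsf S_0>R_0$. We apply Proposition \ref{prop:K}(b), and then \eqref{eq:main} to $\lambda\wedge R$. The truncation changes $m\mu_1$ by at most $C\mathsf S_0$, and the truncated mean is bounded. Hence
\[
nm\big(\mu_1(\lambda\wedge R)-\bar\mu\big)^2\le C(\hat q+n\mathsf S_0),
\qquad\text{and so}\qquad
\Xi\le C(\theta^2+c_*)(\hat q+n\mathsf S_0)+C .
\]
For small $c_*$ and $\theta$, Lemma \ref{lem:Q} and H\"older's inequality show that $\E_{\mathbb Q}e^{2\Xi}\le C$. In particular, the event $\mathsf S_0>0$ contributes $o(1)$.

Now let $x=x_n$ converge. On the event $\mathsf S_0=0$, the vector $m(\mu_1-\bar\mu,\mu_2-\bar\mu_2)$ is an affine function of $(q_1,q_2)$. By Lemma \ref{lem:Q}(c), it converges to a Gaussian vector $\mathcal N=(\mathcal N_1,\mathcal N_2)$, whose law depends continuously on the limit of $x_n$. Taylor expansion in \eqref{eq:main} gives
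\begin{equation}\label{eq:C}
\log\E_{\mathbb Q}e^\Xi\to\mathcal C(x):=H_0+\log\E\exp\Big(\tfrac12F''(\bar\mu)\mathcal N_1^2+\nabla_{(\mu_1,\mu_2)}G(u)\cdot\mathcal N\Big).
\end{equation}
Here $H_0$ and the gradient are evaluated at the limiting moments. The function $\mathcal C$ is continuous, and since the sequence was arbitrary, the convergence is uniform. This proves \eqref{eq:gap}. Taking $x=t=0$ gives $\mathcal C(0)=0$.

At $x=0$, we have $F''(1)=\frac\beta2\frac\kappa{1+\kappa}$, and the linear term in \eqref{eq:C} is $\frac\kappa2(\mathcal N_2-4\mathcal N_1)$. By Lemma \ref{lem:Q}(c), $\mathcal N_1$ is centered with variance $2/\beta$. The variable $\mathcal N_2-4\mathcal N_1$ is independent of $\mathcal N_1$, with mean $\alpha+2/\beta-1$ and variance $4/\beta$. The identity $\mathcal C(0)=0$ thus becomes \eqref{eq:H0}.

Finally, suppose that $nx\to0$. Then $\gamma-1=O(x)$, and the exponent in \eqref{eq:gap} is $O(n^2x^2+nx)+o(1)=o(1)$. By rescaling,
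\[
\frac{\mathcal E_n^{\rm G}(\gamma x,\gamma t)}{\mathcal E_n^{\rm G}(x,t)}=\gamma^{\beta nm/2}\,\E_{\mathbb Q_{x,t}}\exp\Big(-\frac\beta2n(\gamma-1)(n+nx+q_1)\Big).
\]
This tends to $1$ by Lemma \ref{lem:Q}(b). \qed

\subsection{Proof of Theorem \ref{thm:pole}}
We have $\mathbb P_{n,t}(\lambda_{\min}>x)=\mathcal E_n(x,t)/\mathcal E_n(0,t)$. Part (a) follows from the last assertion of Theorem \ref{thm:gap}, applied to the numerator and the denominator.

For (b), let $\alpha=0$. Translation in \eqref{eq:lag} gives $\mathcal E_n^{\rm G}(x,t)=e^{-n^2x}\,\E e^{-T}$, where $y$ has the law \eqref{eq:lag}. Put $\mathsf g=\sum_i(x+y_i)^{-1}$. Integration by parts along $y/(x+y)$ gives
\[
x\,\E\mathsf g^2=n\,\E\sum_i\frac{y_i}{x+y_i}\le n^2 .
\]
Hence $\E T\le nt^\nu x^{1-\nu}\E\mathsf g\le Cs^{1/2-\nu}$, and, uniformly in $n$,
\begin{equation}\label{eq:EG}
\mathcal E_n^{\rm G}(x,t)=e^{-n^2x}\big(1+O(s^{-1/2})\big).
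\end{equation}
For fixed $s$, the ratio $\mathcal E_n^{\rm G}(s/4n^2,t)/\mathcal E_n^{\rm G}(0,t)$ tends to $\mathcal D(s;\Lambda)$. Comparing \eqref{eq:EG} with \eqref{eq:DXZ} and then letting $s\to\infty$, we find
\[
\lim_{n\to\infty}\log\mathcal E_n^{\rm G}(0,t)=-\int_0^\Lambda\Big(\mathsf r(y)-\frac18\Big)\frac{dy}{2y}.
\]
By Theorem \ref{thm:gap}, $\log\mathcal E_n(0,t)$ has the same limit. Inserting \eqref{eq:EG}, evaluated at $(\gamma_xx,\gamma_xt)$, into \eqref{eq:gap} yields \eqref{eq:pole}. \qed

\end{document}
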